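\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\bx}{\mathbf x}

\title{Hyperuniformity and Gaussian Fluctuations for\\ Coulomb and Riesz Gases at High Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Particles in $\R^d$ that repel each other through the potential $|u|^{-s}$, $s<d$, are expected to form a hyperuniform point process, with a structure factor that vanishes like $|k|^{d-s}$. Proofs have mostly been limited to one dimension, to logarithmic or hierarchical interactions, and to dilute Coulomb systems. We prove the prediction for the canonical periodic gas in every dimension, for all $s>0$ with $d-2\le s<d$ and all sufficiently high temperatures, the threshold being independent of the number of particles. The structure factor is within absolute constants of the Debye--H\"uckel formula at every wave vector and obeys the Stillinger--Lovett sum rule. We deduce the exact order of the number variance in balls, and a central limit theorem for smooth linear statistics at all diverging scales. The proof views a variance as the information in an optimal estimating function, and bounds it through the Fredholm operator that governs the optimal weight.
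\end{abstract}

\section{INTRODUCTION}

A stationary point process is called hyperuniform if the variance of the number of points in a large ball is negligible compared with the volume of the ball (Torquato and Stillinger, 2003). Short range interactions cannot produce this behaviour under rather general conditions (Dereudre and Flimmel, 2024). The natural candidates among Gibbs processes are therefore the Riesz gases, whose pair potential is proportional to $|u|^{-s}$ with $s<d$, and in particular the Coulomb gas, $s=d-2$. Physical arguments predict that the structure factor of such a gas is asymptotic to $1/[\beta\hat g(k)]$ as $k\to0$, where $\beta$ is the inverse temperature and $\hat g$ is the Fourier transform of the potential. In the Coulomb case this is the sum rule of Stillinger and Lovett (1968), and the number variance should grow like the surface area (Martin and Yalcin, 1980; Jancovici et al., 1993). Derivations of these laws generally assume that correlations decay sufficiently fast (Martin, 1988). Lewin (2022) surveys the subject and its open problems.

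Unconditional results are scarce. Boursier (2021) obtained sharp fluctuation results for $d=1$, where the energy is convex in the ordered positions. For the logarithmic gas in the plane, Lebl\'e (2021) proved hyperuniformity, and Lebl\'e and Serfaty (2018) and Bauerschmidt et al.\ (2019) proved central limit theorems. Chatterjee (2019) treated a hierarchical version of the three-dimensional Coulomb gas. For the true gas in three dimensions, the central limit theorem of Serfaty (2023) is conditional, while that of Peilen and Serfaty (2025) for Riesz gases concerns small exponents and a restricted range of scales. Finally, the cluster expansions of Brydges and Federbush (1980) and Imbrie (1983) give exponential screening for certain grand canonical states of dilute three-dimensional Coulomb systems, including jellium. They rely on the exponential decay of the screened potential, which is lost when $s>d-2$. We know of no earlier determination, at any fixed positive temperature, of the order of the structure factor or of the number variance for a Riesz gas with $d\ge2$ and $d-2<s<d$.

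In this paper we settle these questions at high temperature for every $d\ge1$ and every $s>0$ with $d-2\le s<d$. With $\hat g(k)=|k|^{s-d}$ and unit intensity, we show that the structure factor $S_N$ of the gas of $N$ particles satisfies
\[
\frac{1/2}{1+\beta\hat g(k)}\le S_N(k)\le\frac{640}{1+\beta\hat g(k)}
\]
for all $N$ and all $k\neq0$, as soon as $\beta\le\beta_0(d,s)$. Moreover $\beta\hat g(k)S_N(k)\to1$ as $k\to0$, uniformly in $N$. The number variance in a ball of radius $R$ is then of order $R^{d-1}$, $R^{d-1}\log R$ or $R^s$, according as $s$ is below, equal to or above $d-1$. Smooth linear statistics are asymptotically normal at every scale between the interparticle distance and the size of the system. The potential is not regularized, and no decay of correlations is assumed. We obtain nothing at low temperature.

The method comes from statistics. Guan et al.\ (2015) found the optimal estimating function for an intensity by writing the variance of a general estimating function as the quadratic form of a Fredholm operator $I+T$. The maximal information is then a quadratic form in $(I+T)^{-1}$. We use this relation in the opposite direction. The variance of a linear statistic is itself a maximal information, so a lower bound on the relevant operator gives an upper bound on the variance. For a Riesz gas the operator is large at small wave numbers, which is the source of hyperuniformity. It need not be positive, however, and the main step of the proof is to control its negative part.

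After some background on Riesz gases and estimating functions, we derive the basic variance inequalities in Section~3. Section~4 applies them to the structure factor (results R1 and R2), and Section~5 treats counts and linear statistics (R3 and R4). The supporting lemmas L1--L4 are proved in the appendices.

\section{BACKGROUND}

We first define the model and then review the estimating functions to be used. The letter $C$ denotes finite constants that depend only on $d$ and $s$, while $C_\beta$ may also depend on $\beta$.

\subsection{Riesz Gases and the Structure Factor}

Let $N\ge2$ be an integer, $L=N^{1/d}$, and let $W=\R^d/L\Z^d$ be the torus of volume $N$. We write $|u|$ for the distance from $u\in W$ to the origin. Wave vectors $k$ range over $(2\pi/L)\Z^d$, and $\hat f(k)=\int_Wf(u)e^{-\ii k\cdot u}\dd u$. At most $C(La)^d$ nonzero wave vectors have length less than $a$. Hence
\begin{equation}\label{eq:sums}
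N^{-1}\sum_{k\ne0}A(|k|)\le C\int_{\R^d}A(|\xi|)\dd\xi\qquad\text{for decreasing }A\ge0 .
\end{equation}
The following two conditions are in force throughout.
\begin{enumerate}
\item[C1] $s>0$ and $d-2\le s<d$. We put $\alpha=d-s\in(0,2]$ and $\sigma=\min(s,\alpha)/2$.
\item[C2] $0<\beta\le\beta_0$, where $\beta_0=\beta_0(d,s)\le1$ is small enough for the finitely many requirements met below.
\end{enumerate}
The periodic Riesz potential $g$ is defined by $\hat g(0)=0$ and $\hat g(k)=|k|^{-\alpha}$ for $k\ne0$. Equivalently,
\begin{equation}\label{eq:heat}
g=\int_0^\infty(h_t-N^{-1})\,\nu(\mathrm dt),\qquad \nu(\mathrm dt)=t^{\alpha/2-1}\dd t/\Gamma(\alpha/2),
\end{equation}
where $h_t$ is the heat kernel on $W$, $\hat h_t(k)=e^{-t|k|^2}$. The function $g$ is smooth away from $0$, and near $0$ it differs from a positive multiple of $|u|^{-s}$ by a smooth function. Since $L^sg(L\,\cdot)$ does not depend on $L$,
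\begin{equation}\label{eq:gbounds}
g\ge-C,\qquad|\nabla^jg(u)|\le C|u|^{-s-j},\quad j=0,1,2,3 .
\end{equation}

For a configuration $\bx=\{x_1,\dots,x_n\}$ let $H(\bx)=\sum_{i<j}g(x_i-x_j)$. Let $\EE_n$ and $\Var_n$ refer to $n$ points on $W$ with joint density proportional to $e^{-\beta H}$. The Riesz gas is the case $n=N$, which has unit intensity. Any other intensity reduces to this one by scaling, with $\beta$ multiplied by the intensity to the power $s/d$. The structure factor is
\[
S_N(k)=N^{-1}\EE_N|\rho_k|^2,\qquad\rho_k=\sum_{u\in X}e^{\ii k\cdot u},\qquad k\ne0 .
\]
By translation invariance the $\rho_k$, $k\ne0$, are centred and orthogonal, so for bounded real $f$,
\begin{equation}\label{eq:parseval}
\Var_N\sum_{u\in X}f(u)=N^{-1}\sum_{k\ne0}S_N(k)|\hat f(k)|^2 .
\end{equation}

\subsection{Takacs--Fiksel Estimating Functions}

Consider a point process $X$ on $W$ with at most $2N$ points. Suppose that its density with respect to the unit rate Poisson process is almost everywhere positive on such configurations, and that its Papangelou conditional intensity $\lambda(u,\bx)$ is bounded. The Georgii--Nguyen--Zessin formula (Nguyen and Zessin, 1979) states that for bounded or non-negative $\phi$,
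\begin{equation}\label{eq:gnz}
\EE\sum_{u\in X}\phi(u,X\setminus u)=\EE\int_W\phi(u,X)\lambda(u,X)\dd u .
\end{equation}
Each bounded weight $\phi$ thus gives an unbiased estimating function
\[
e_\phi=\sum_{u\in X}\phi(u,X\setminus u)-\int_W\phi(u,X)\lambda(u,X)\dd u .
\]
We often omit the argument $X$. Let $D_uF(\bx)=F(\bx\cup u)-F(\bx)$ and
\[
\lambda_2(u,v,\bx)=\lambda(u,\bx)\lambda(v,\bx\cup u)=\lambda(v,\bx)\lambda(u,\bx\cup v).
\]
We call $\phi$ a gradient weight if $\phi(u,\bx)=D_uG(\bx)$ for a bounded function $G$.

\subsection{Variances as Maximal Informations}

Suppose that the density of $X$ is tilted by $e^{\theta F}$. At $\theta=0$ the Fisher information is $\Var F$, and an unbiased estimating function $e$ has sensitivity $\Cov(F,e)$. The Godambe information $\Cov(F,e)^2/\Var e$ (Heyde, 1997) is the maximum of $2\Cov(F,ae)-\Var(ae)$ over real $a$, and
\begin{equation}\label{eq:residual}
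\Var(F-e)=\Var F-[2\Cov(F,e)-\Var e].
\end{equation}
An estimating function is therefore nearly optimal exactly when a multiple of it is close to $F-\EE F$. The next lemma says that the gradient weights are rich enough to attain the Fisher information, and it gives their variances.
\begin{enumerate}
\item[L1] For bounded $F$,
\begin{equation}\label{eq:variational}
\Var F=\sup_\phi\Big\{2\EE\int_WD_uF\,\phi(u)\lambda(u)\dd u-\Var e_\phi\Big\},
\end{equation}
where $\phi$ ranges over the gradient weights. For each of these,
\begin{equation}\label{eq:vare}
\Var e_\phi=\EE\int_W\phi(u)\,[(I+T_X)\phi](u)\,\lambda(u)\dd u+B(\phi),
\end{equation}
where
\[
(T_\bx\phi)(u)=\int_W[\lambda(v,\bx)-\lambda(v,\bx\cup u)]\phi(v,\bx)\dd v,\qquad
B(\phi)=\EE\int_{W^2}[D_v\phi(u)]^2\lambda_2(u,v)\dd u\dd v .
\]
\end{enumerate}
This lemma is known in substance (see Section~3.4), and Appendix~A contains a short proof. If $B$ were absent and $I+T_X$ were positive, optimizing over all weights in \eqref{eq:variational} would lead to the Fredholm equation $(I+T_X)\phi=DF$. We shall not solve this equation, since a lower bound on \eqref{eq:vare} is enough.

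\section{A BOUND FOR THE OPTIMAL ESTIMATING FUNCTION}

The Riesz gas has a fixed number of points, so L1 does not apply to it directly. We embed it in a process whose number of points stays close to $N$.

\subsection{An Auxiliary Process}

Fix $\gamma$ with $L^{-\sigma/2}/2\le\gamma\le1/2$ and define
\[
q_N=1-\gamma,\qquad q_{2N-1}=q_{2N}=0,\qquad q_j=1-\gamma^2\ \text{ for all other }0\le j\le2N .
\]
Let $z_0>0$ and $z_{j+1}=q_jz_j$. The auxiliary process has density proportional to $z_0\cdots z_{n-1}e^{-\beta H(\bx)}$, where $n=n(\bx)$ is the number of points. It has at most $2N$ points, and given $n$ its expectation is $\EE_n$. From now on $\PP$, $\EE$ and $\Var$ without a subscript refer to this process. As $z_0$ runs from $0$ to $\infty$, the probability $\PP(n>N)$ moves continuously from $0$ to $1$. We choose $z_0$ so that
\begin{equation}\label{eq:median}
\PP(n>N)=1/2 .
\end{equation}
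The conditional intensity is
\[
\lambda(u,\bx)=z_ne^{-\beta V_\bx(u)},\qquad V_\bx(u)=\sum_{v\in\bx}g(u-v).
\]
It is bounded for each fixed $N$, by \eqref{eq:gbounds}. With the Mayer function $m=1-e^{-\beta g}$, the kernel of $T_\bx$ is
\begin{equation}\label{eq:kernel}
\lambda(v,\bx)-\lambda(v,\bx\cup u)=\lambda(v,\bx)\,[1-q_n+q_nm(u-v)] .
\end{equation}

\subsection{Controlling the Negative Part of $T$}

At long distances $m$ behaves like $\beta g$, which is positive definite. The flat core of $m$ destroys positive definiteness, but only by a small amount. Put
\[
c_k=|k|^\alpha/\beta,\qquad\mu(k)=c_k^{-1}\big[1-\tfrac12\min(1,|k|)^\sigma\big].
\]
\begin{enumerate}
\item[L2] There is a constant $C_1=C_1(d,s)$ such that $\hat m(k)\ge\mu(k)-C_1\beta$ for $k\ne0$. Moreover $\hat m(0)\ge-NL^{-\sigma}/8$.
\end{enumerate}
The defect $C_1\beta$ contributes a negative term proportional to $\int\phi^2\lambda^2$ to \eqref{eq:vare}. It cannot be absorbed by $\int\phi^2\lambda$ configuration by configuration. Indeed, a large hole in $\bx$ creates a deep potential well, in which $\lambda$ has no bound that is uniform in $N$. The following inequality shows that the term $B(\phi)$ pays for such wells.
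\begin{enumerate}
\item[L3] There is a constant $C_2=C_2(d,s)$ such that for every bounded weight $\phi$,
\[
\EE\Big[1(n\le2N-2)\int_W\phi^2\lambda^2\dd u\Big]\le C_2\Big[\EE\int_W\phi^2\lambda\dd u+B(\phi)\Big].
\]
\end{enumerate}
These two lemmas are proved in Appendices~B and~C.

Let $\phi$ be a gradient weight and write $\eta(u)=\phi(u,X)\lambda(u,X)$. By \eqref{eq:kernel} and Parseval's identity,
\[
\int_W\phi\,(T_X\phi)\,\lambda\dd u=\big[1-q_n+q_n\hat m(0)/N\big]\hat\eta(0)^2+\frac{q_n}N\sum_{k\ne0}\hat m(k)|\hat\eta(k)|^2 .
\]
Since $1-q_n\ge\gamma^2\ge L^{-\sigma}/4$, L2 shows that the first bracket is at least $(1-q_n)/2$. It also allows us to replace $\hat m$ by $\mu$ in the sum, at a cost of at most $C_1\beta\,1(n\le2N-2)\int\eta^2$. We require that $C_1C_2\beta_0\le1/2$. Then L3 and \eqref{eq:vare} give
\begin{equation}\label{eq:coercive}
\Var e_\phi\ge\EE\Big[\frac12\int_W\phi^2\lambda\dd u+\frac{1-q_n}2\,\hat\eta(0)^2+\frac{q_n}N\sum_{k\ne0}\mu(k)|\hat\eta(k)|^2\Big].
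\end{equation}

\subsection{Variance Inequalities}

We insert \eqref{eq:coercive} in \eqref{eq:variational}, keep one of its three terms on each configuration, and use $2ab-\kappa b^2\le a^2/\kappa$.

The first term gives the Poincar\'e inequality $\Var F\le2\EE\int(D_uF)^2\lambda\dd u$. We apply it to the real and imaginary parts of $\rho_k$. Since $\EE\int\lambda\dd u=\EE n$, we get
\begin{equation}\label{eq:poisson}
\EE|\rho_k|^2\le2\EE n\le4N,\qquad k\neq0 .
\end{equation}

If $F=a(n)$, then $D_uF$ does not depend on $u$, and the second term gives
\[
\Var a(n)\le2\EE\frac{[a(n+1)-a(n)]^2}{1-q_n}.
\]
Let $\pi_N=\PP(n=N)$. The choice $a(n)=1(n>N)$ and \eqref{eq:median} yield $1/4\le2\pi_N/\gamma$. The choice $a(n)=n$ yields $\Var n\le2/\gamma^2$. By \eqref{eq:median}, $N$ is a median of $n$, and so it lies within one standard deviation of $\EE n$. Hence
\begin{equation}\label{eq:count}
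\pi_N\ge\gamma/8,\qquad\EE(n-N)^2\le4/\gamma^2,\qquad\PP(n=2N)\le4/(\gamma N)^2 .
\end{equation}

Finally, let $F=\sum_{u\in X}f(u)$ with $f(u)=\cos(k\cdot u)$ or $\sin(k\cdot u)$, so that $D_uF=f(u)$. When $n\le2N-2$ we use the third term, and the contribution to \eqref{eq:variational} is at most $\int f^2\dd u/[q_n\mu(k)]$. When $n=2N-1$ we use the first term, and the contribution is at most $2\int f^2\lambda\dd u$. When $n=2N$ we have $\lambda=0$. By \eqref{eq:gnz}, $\EE[1(n=2N-1)\int\lambda\dd u]=2N\PP(n=2N)$. Adding the bounds for the cosine and the sine, and using $1/(1-a)\le1+2a$ for $0\le a\le1/2$, we obtain
\begin{equation}\label{eq:longwave}
\EE|\rho_k|^2\le\frac N{\mu(k)}\,(1+2\gamma^2+2\gamma\pi_N)+\frac{16}{\gamma^2N}.
\end{equation}

\subsection{Relation to Existing Methods}

The covariance formula behind \eqref{eq:vare} is Lemma~3.1 of Coeurjolly and Rubak (2013). Coeurjolly et al.\ (2016) carried the approach of Guan et al.\ (2015) over to Gibbs processes. They discard the term corresponding to $B$ and solve the remaining Fredholm equation, which gives their semi-optimal weight. In our argument $B$ has to be kept.

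For gradient weights, \eqref{eq:vare} is also the Bochner identity for spatial birth and death dynamics (Boudou et al., 2006), and \eqref{eq:variational} is a jump analogue of the variance formulae of Brascamp and Lieb (1976) and Helffer and Sj\"ostrand (1994). Kondratiev et al.\ (2013) used positivity of $I+T_\bx$, in particular for positive definite Mayer functions, to prove spectral gaps. G\"obel et al.\ (2026) derive uniqueness and mixing from such gaps. That criterion concerns each configuration separately, and it is obstructed here by the wells described above. The additional ingredients in this paper are L3, the use of the divergence of $\hat m$ at the origin, and the passage to a fixed number of points. The averaging in the proof of L3 is related to the isotropic averaging of Thoma (2024).

\section{THE STRUCTURE FACTOR}

Upper bounds on variances required control of all estimating functions. A lower bound needs only one good estimating function, and we take one of the variational type considered by Baddeley and Dereudre (2013). For a smooth vector field $\psi$ on $W$ let
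\[
\tilde e_\psi=\sum_{i=1}^n\big[\operatorname{div}\psi(x_i)-\beta\,\psi(x_i)\cdot\nabla_iH\big].
\]
The function $e^{-\beta H}$ is smooth on $W^n$ and vanishes to infinite order where two points coincide. Integration by parts thus gives
\begin{equation}\label{eq:ibp}
\EE_n[\tilde e_\psi\Psi]=-\EE_n\sum_i\psi(x_i)\cdot\nabla_i\Psi
\end{equation}
whenever $\Psi$ is smooth off the diagonals and $\Psi$, $\nabla\Psi$ have at most power singularities on them. Write $\tilde e_k$ for the estimating function with $\psi_k(u)=-\ii k|k|^{-2}e^{\ii k\cdot u}$. Then $\EE_n[\tilde e_k\bar\rho_k]=n$. Appendix~D gives its variance.
\begin{enumerate}
\item[L4] For each $k\ne0$ there are numbers $\omega(\ell)\ge0$ with $\sum_{\ell\neq0}\omega(\ell)\le C$ such that for all $n\le2N$,
\[
\Big|\EE_n|\tilde e_k|^2-n-\frac{n^2}{c_kN}\Big|\le C\beta\Big[N+\sum_{\ell\ne0}\omega(\ell)\EE_n|\rho_\ell|^2\Big].
\]
\end{enumerate}

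\subsection{Debye--H\"uckel Bounds}

Our first main result is the following.
\begin{enumerate}
\item[\bf R1] Under C1 and C2, for all $N\ge2$ and all $k\ne0$,
\[
\frac{1/2}{1+\beta|k|^{-\alpha}}\le S_N(k)\le\frac{640}{1+\beta|k|^{-\alpha}} .
\]
\end{enumerate}
Proof of R1 [L1--L4]: Take $\gamma=1/2$. We have $\mu(k)\ge1/(2c_k)$ and $c_k\ge L^{-\alpha}\ge1/N$, so \eqref{eq:longwave} gives $\EE|\rho_k|^2\le4Nc_k+64/N\le36Nc_k$. Also $\pi_N\ge1/16$ and $\EE_N|\rho_k|^2\le\EE|\rho_k|^2/\pi_N$. Together with \eqref{eq:poisson} this shows that
\[
S_N(k)\le16\min(4,36c_k)\le640\,c_k/(1+c_k),
\]
which is the upper bound. In particular $\EE_N|\rho_\ell|^2\le640N$ for all $\ell\ne0$, and L4 becomes
\begin{equation}\label{eq:varek}
\big|N^{-1}\EE_N|\tilde e_k|^2-1-c_k^{-1}\big|\le C\beta .
\end{equation}
By the Cauchy--Schwarz inequality, $N^2\le NS_N(k)\,\EE_N|\tilde e_k|^2$. This last step is the classical inequality of Mermin (1968). The lower bound follows once $C\beta_0\le1$ in \eqref{eq:varek}. \hfill$\square$

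\subsection{The Stillinger--Lovett Sum Rule}

For long waves $\tilde e_k$ is asymptotically optimal, and this identifies the constant. Let $Y_k=|\rho_k-c_k\tilde e_k|^2$.
\begin{enumerate}
\item[\bf R2] Under C1 and C2, for all $N$ and all $0<|k|\le1$,
\[
\big|\beta|k|^{-\alpha}S_N(k)-1\big|\le C\beta^{-1}|k|^{\sigma/2}\qquad\text{and}\qquad\EE_NY_k\le C\beta^{-1}|k|^{\sigma/2}\,c_kN .
\]
\end{enumerate}
Proof of R2 [L1--L4, R1]: Take $\gamma=|k|^{\sigma/2}/2$, which is admissible because $1/L\le|k|\le1$. Averaging L4 over $n$ and using \eqref{eq:poisson} gives $\EE|\tilde e_k|^2\le\EE n^2/(c_kN)+CN$. Therefore
\[
\EE Y_k=\EE|\rho_k|^2-2c_k\EE n+c_k^2\EE|\tilde e_k|^2\le\EE|\rho_k|^2-c_kN+\frac{c_k}N\EE(n-N)^2+Cc_k^2N .
\]
Now $1/\mu(k)=c_k/(1-2\gamma^2)\le c_k(1+4\gamma^2)$. By \eqref{eq:longwave} and \eqref{eq:count},
\[
\frac{\EE Y_k}{c_kN}\le8\gamma^2+4\gamma\pi_N+\frac{16}{c_k\gamma^2N^2}+\frac4{\gamma^2N^2}+Cc_k .
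\]
Since $1/N\le|k|^d$ and $c_k\ge|k|^\alpha$, the two fractions on the right are at most $C|k|^{2d-\alpha-\sigma}\le C\gamma^2$. Also $c_k\le4\gamma^2/\beta$. As $Y_k\ge0$ and $\pi_N\ge\gamma/8$,
\[
\frac{\EE_NY_k}{c_kN}\le\frac{\EE Y_k}{\pi_Nc_kN}\le\frac{C\gamma^2}{\beta\pi_N}+4\gamma\le\frac{C\gamma}\beta .
\]
This is the second claim. By \eqref{eq:varek}, $\EE_NY_k$ differs from $NS_N(k)-c_kN$ by at most $Cc_k^2N$, and the first claim follows. \hfill$\square$

\medskip
The last display explains the special value of $q_N$. It makes $\pi_N$ of order at least $\gamma$, whereas the loss from all other values of $n$ is only of order $\gamma^2$.

\section{ASYMPTOTIC THEORY}

\subsection{Number Variance}

Let $N_R$ be the number of points in a ball of radius $R$, and define
\[
a(R)=\begin{cases}R^{d-1},&s<d-1,\\R^{d-1}\log R,&s=d-1,\\R^s,&s>d-1.\end{cases}
\]
\begin{enumerate}
\item[\bf R3] Under C1 and C2, $\Var_NN_R\le C_\beta a(R)$ for $2\le R<L/2$, and $\liminf_{N\to\infty}\Var_NN_R\ge a(R)/C_\beta$ for $R\ge2$. Every weak limit point of the Riesz gases as $N\to\infty$ is a stationary hyperuniform point process on $\R^d$ with unit intensity.
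\end{enumerate}
Proof of R3 [R1]: Up to factors depending on $\beta$, $S_N(k)$ lies above and below $\min(1,|k|^\alpha)$. The squared modulus of the Fourier transform of the ball is $(2\pi R/|k|)^dJ_{d/2}(R|k|)^2\le CR^{2d}(1+R|k|)^{-d-1}$, where $J_{d/2}$ is the Bessel function. The summand in \eqref{eq:parseval} is thus at most $C_\beta R^{2d-\alpha}$ for $|k|\le1/R$, and at most $C_\beta R^{d-1}\min(1,|k|^\alpha)|k|^{-d-1}$ otherwise. By \eqref{eq:sums},
\[
\Var_NN_R\le C_\beta\Big[R^s+R^{d-1}\int_{1/R}^\infty\min(1,t^\alpha)\,t^{-2}\dd t\Big]\le C_\beta a(R).
\]
Passing to the limit in the Riemann sums gives
\[
\liminf_N\Var_NN_R\ge C_\beta^{-1}R^d\int_0^\infty\min\{1,(t/R)^\alpha\}\,J_{d/2}(t)^2\,\frac{\mathrm dt}t .
\]
The integral of $J_{d/2}^2$ over $[t,2t]$ is bounded away from zero for $t\ge1$. Summing over dyadic intervals yields the lower bound.

The periodic extensions of the gases are stationary with unit intensity, and hence tight. Counts in a fixed ball are bounded in $L^2$, so every limit has unit intensity. By Fatou's lemma its number variance is at most $C_\beta a(R)=o(R^d)$. \hfill$\square$

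\subsection{Gaussian Fluctuations}

Let $f$ be a real, smooth, compactly supported function on $\R^d$, with Fourier transform $\hat f$. Define
\[
f_R(u)=\sum_{j\in\Z^d}f\Big(\frac{u+Lj}R\Big),\qquad F_R=\sum_{u\in X}f_R(u)-R^d\int_{\R^d}f .
\]
\begin{enumerate}
\item[\bf R4] Assume C1 and C2, with $\beta$ fixed. Let $N\to\infty$ and $R=R_N\to\infty$ with $R/L\to0$. Then, for the Riesz gas, $R^{-s/2}F_R$ converges in distribution to a centred normal variable with variance
\[
\Sigma=\frac1{\beta(2\pi)^d}\int_{\R^d}|\xi|^\alpha|\hat f(\xi)|^2\dd\xi .
\]
If instead $R=L$, the same holds with $\Sigma=\beta^{-1}\sum_{\xi\in2\pi\Z^d}|\xi|^\alpha|\hat f(\xi)|^2$.
\end{enumerate}
By linearity the convergence is joint for finitely many $f$. In the Coulomb case with $R/L\to0$ we have $\Sigma=\beta^{-1}\int|\nabla f|^2$, which identifies the limit of the electric potential as the Gaussian free field. The proof uses \eqref{eq:residual} in the form given by R2, followed by a Stein type argument as in Lambert et al.\ (2019).

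\medskip\noindent
Proof of R4 [R1, R2]: Constants in this proof may depend on $f$. We have $\hat f_R(k)=R^d\hat f(Rk)$ and $F_R=N^{-1}\sum_{k\ne0}\hat f_R(k)\rho_k$. Consider the real smooth vector field
\[
\psi=N^{-1}\sum_{k\ne0}c_k\hat f_R(k)\psi_k .
\]
A translation by $u$ multiplies $\rho_k-c_k\tilde e_k$ by $e^{\ii k\cdot u}$, so these variables are orthogonal. For every $k\neq0$ we have $\EE_NY_k\le C_\beta N(|k|^{\alpha+\sigma/2}+|k|^{2\alpha})$. This follows from R2 if $|k|\le1$, and from R1 and \eqref{eq:varek} otherwise. Since $\hat f$ decreases rapidly, \eqref{eq:sums} gives
\begin{equation}\label{eq:close}
\EE_N(F_R-\tilde e_\psi)^2=N^{-2}\sum_{k\ne0}|\hat f_R(k)|^2\,\EE_NY_k\le C_\beta R^{s-\sigma/2}.
\end{equation}

Let $\tau=-\psi\cdot\nabla f_R$ and $Q=R^{-s}\sum_{u\in X}\tau(u)$. Then
\[
\EE_NQ=R^{-s}\int_Wf_R\operatorname{div}\psi\dd u=\frac1\beta\Big(\frac RL\Big)^d\sum_{\xi\in(2\pi R/L)\Z^d}|\xi|^\alpha|\hat f(\xi)|^2\to\Sigma .
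\]
By \eqref{eq:sums}, $\sup|\psi|\le N^{-1}\sum_{k\neq0}c_k|k|^{-1}|\hat f_R(k)|\le C_\beta R^{1-\alpha}$. Moreover $\int_W|\nabla f_R|^2\le CR^{d-2}$. Hence \eqref{eq:parseval} and R1 give $\Var_NQ\le CR^{-2s}\int\tau^2\le C_\beta R^{-d}$, so that $Q\to\Sigma$ in $L^2$.

Put $\Psi_t=\exp(\ii tR^{-s/2}F_R)$ and $\chi_N(t)=\EE_N\Psi_t$. By \eqref{eq:close} and \eqref{eq:ibp}, uniformly for bounded $t$,
\[
\chi_N'(t)=\ii R^{-s/2}\EE_N[\tilde e_\psi\Psi_t]+o(1)=-t\,\EE_N[Q\Psi_t]+o(1)=-t\Sigma\chi_N(t)+o(1).
\]
Since $\chi_N(0)=1$, it follows that $\chi_N(t)\to e^{-\Sigma t^2/2}$. \hfill$\square$

\section{DISCUSSION}

The restriction to high temperature cannot simply be removed from our argument, because the negative part of $T$ must be small enough to be absorbed through L3. Hyperuniformity is expected at all temperatures, and we have not proved that stronger statement. The constant $\beta_0$ could be extracted from the proofs, but we have made no attempt to optimize it.

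The two restrictions in C1 have different origins. The condition $s\ge d-2$ matters in L3, where we need $e^{-t|k|^\alpha}$ to be the Fourier transform of a probability density. The condition $s>0$ ensures that $m$ is close to $\beta g$ at long distances, uniformly in the volume. Logarithmic gases are therefore not covered.

For $d=3$ and $s=1$, screening in a dilute plasma is not itself new, in view of Imbrie (1983). In that case our contribution is a set of bounds, a sum rule and a limit theorem for the canonical ensemble, obtained without an expansion. For $s>d-2$, R2 shows that the structure factor behaves like $|k|^\alpha$ with $\alpha<2$, which is incompatible with exponential decay of correlations. It would be interesting to know whether \eqref{eq:coercive} also yields the rate of this decay, and uniqueness of the limit in R3.

\section*{REFERENCES}
\begingroup\small\setlength{\parindent}{0pt}\setlength{\parskip}{2pt}

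Baddeley, A. and Dereudre, D. (2013). Variational estimators for the parameters of Gibbs point process models. \emph{Bernoulli} 19, 905--930.

Bauerschmidt, R., Bourgade, P., Nikula, M. and Yau, H.-T. (2019). The two-dimensional Coulomb plasma: quasi-free approximation and central limit theorem. \emph{Adv. Theor. Math. Phys.} 23, 841--1002.

Boudou, A.-S., Caputo, P., Dai Pra, P. and Posta, G. (2006). Spectral gap estimates for interacting particle systems via a Bochner-type identity. \emph{J. Funct. Anal.} 232, 222--258.

Boursier, J. (2021). Optimal local laws and CLT for the circular Riesz gas. arXiv:2112.05881.

Brascamp, H. J. and Lieb, E. H. (1976). On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems. \emph{J. Funct. Anal.} 22, 366--389.

Brydges, D. C. and Federbush, P. (1980). Debye screening. \emph{Comm. Math. Phys.} 73, 197--246.

Chatterjee, S. (2019). Rigidity of the three-dimensional hierarchical Coulomb gas. \emph{Probab. Theory Related Fields} 175, 1123--1176.

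Coeurjolly, J.-F., Guan, Y., Khanmohammadi, M. and Waagepetersen, R. (2016). Towards optimal Takacs--Fiksel estimation. \emph{Spatial Statistics} 18, 396--411.

Coeurjolly, J.-F. and Rubak, E. (2013). Fast covariance estimation for innovations computed from a spatial Gibbs point process. \emph{Scand. J. Statist.} 40, 669--684.

Dereudre, D. and Flimmel, D. (2024). Non-hyperuniformity of Gibbs point processes with short-range interactions. \emph{J. Appl. Probab.} 61.

G\"obel, A., Jenssen, M., Michelen, M., Pappik, M., Perkins, W. and Schiller, L. (2026). Uniqueness, analyticity and mixing for Gibbs point processes via spectral gaps. arXiv:2606.28009.

Guan, Y., Jalilian, A. and Waagepetersen, R. (2015). Quasi-likelihood for spatial point processes. \emph{J. R. Statist. Soc.} B 77, 677--697. arXiv:1303.0188.

Helffer, B. and Sj\"ostrand, J. (1994). On the correlation for Kac-like models in the convex case. \emph{J. Statist. Phys.} 74, 349--409.

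Heyde, C. C. (1997). \emph{Quasi-Likelihood and Its Application}. Springer, New York.

Imbrie, J. Z. (1983). Debye screening for jellium and other Coulomb systems. \emph{Comm. Math. Phys.} 87, 515--565.

Jancovici, B., Lebowitz, J. L. and Manificat, G. (1993). Large charge fluctuations in classical Coulomb systems. \emph{J. Statist. Phys.} 72, 773--787.

Kondratiev, Y., Kuna, T. and Ohlerich, N. (2013). Spectral gap for Glauber type dynamics for a special class of potentials. \emph{Electron. J. Probab.} 18.

Lambert, G., Ledoux, M. and Webb, C. (2019). Quantitative normal approximation of linear statistics of $\beta$-ensembles. \emph{Ann. Probab.} 47, 2619--2685.

Lebl\'e, T. (2021). The two-dimensional one-component plasma is hyperuniform. arXiv:2104.05109.

Lebl\'e, T. and Serfaty, S. (2018). Fluctuations of two dimensional Coulomb gases. \emph{Geom. Funct. Anal.} 28, 443--508.

Lewin, M. (2022). Coulomb and Riesz gases: the known and the unknown. \emph{J. Math. Phys.} 63, 061101.

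Martin, Ph. A. (1988). Sum rules in charged fluids. \emph{Rev. Mod. Phys.} 60, 1075--1127.

Martin, Ph. A. and Yalcin, T. (1980). The charge fluctuations in classical Coulomb systems. \emph{J. Statist. Phys.} 22, 435--463.

Mermin, N. D. (1968). Crystalline order in two dimensions. \emph{Phys. Rev.} 176, 250--254.

Nguyen, X. X. and Zessin, H. (1979). Integral and differential characterizations of the Gibbs process. \emph{Math. Nachr.} 88, 105--115.

Peilen, L. and Serfaty, S. (2025). Local laws and fluctuations for super-Coulombic Riesz gases. Preprint.

Serfaty, S. (2023). Gaussian fluctuations and free energy expansion for Coulomb gases at any temperature. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 59, 1074--1142.

Stillinger, F. H. and Lovett, R. (1968). General restriction on the distribution of ions in electrolytes. \emph{J. Chem. Phys.} 49, 1991--1994.

Thoma, E. (2024). Overcrowding and separation estimates for the Coulomb gas. \emph{Comm. Pure Appl. Math.} 77.

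Torquato, S. and Stillinger, F. H. (2003). Local density fluctuations, hyperuniformity, and order metrics. \emph{Phys. Rev.} E 68, 041113.

\endgroup

\section*{APPENDIX A. PROOF OF L1}

For square integrable $F$ and bounded $\phi$, \eqref{eq:gnz} gives
\begin{equation}\label{eq:duality}
\EE[Fe_\phi]=\EE\int_WD_uF\,\phi(u)\lambda(u)\dd u .
\end{equation}
It also gives $\EE\int(D_uF)^2\lambda\dd u\le2\EE[F^2(n+\int\lambda\dd u)]$. Since $n$ and $\lambda$ are bounded, the form $\EE\int D_uF\,D_uG\,\lambda\dd u$ is continuous on $L^2(\PP)$.

Suppose that $F\in L^2(\PP)$ is orthogonal to $e_\phi$ for every gradient weight $\phi=DG$. Letting $G$ tend to $F$ in \eqref{eq:duality}, we find that $D_uF(\bx)=0$ for almost all $(u,\bx)$ with $n(\bx)<2N$. By induction on $n$, $F$ is almost surely equal to $F(\emptyset)$. The $e_\phi$ therefore form a dense subspace of the centred variables in $L^2(\PP)$. Now \eqref{eq:variational} follows from \eqref{eq:residual} and \eqref{eq:duality}.

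To obtain \eqref{eq:vare}, take $F=e_\phi$ in \eqref{eq:duality} and note that
\[
D_ue_\phi=\phi(u)+\sum_{v\in X}D_u\phi(v,X\setminus v)-\int_WD_u\phi(v)\,\lambda(v,X\cup u)\dd v+(T_X\phi)(u).
\]
Multiply by $\phi(u)\lambda(u)$, integrate over $u$ and take expectations. The first and last terms give the quadratic form of $I+T_X$. After applying \eqref{eq:gnz} to the sum, the two middle terms give
\[
\EE\int_{W^2}D_u\phi(v)\,[\phi(u,X\cup v)-\phi(u,X)]\,\lambda_2(u,v)\dd u\dd v .
\]
For a gradient weight $D_u\phi(v)=D_uD_vG=D_v\phi(u)$, so this equals $B(\phi)$. \hfill$\square$

\section*{APPENDIX B. PROOF OF L2}

Write $m=\beta g-r$ with $r=e^{-\beta g}-1+\beta g\ge0$. By \eqref{eq:gbounds}, $r(u)\le C\beta|u|^{-s}$ everywhere. For $|u|\ge1$ the function $\beta g$ is bounded, and Taylor's formula and the chain rule give
\[
|\nabla^jr(u)|\le C\beta^2|u|^{-2s-j}\le C\beta^2|u|^{-s-\sigma-j},\qquad j=0,3 .
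\]
Since $0<\alpha-\sigma<3$, it follows that for $R\ge1$,
\begin{equation}\label{eq:rbounds}
\int_{|u|\le R}r\dd u\le C\beta+C\beta^2R^{\alpha-\sigma},\qquad\int_{|u|>R}|\nabla^3r|\dd u\le C\beta^2R^{\alpha-\sigma-3}.
\end{equation}
In particular $-\hat m(0)=\int_Wr\le C\beta L^{\alpha-\sigma}\le C\beta NL^{-\sigma}$, which proves the second claim for small $\beta_0$.

For $k\ne0$ let $b=\pi k/|k|^2$, $R=\max(1,|b|)$ and $\Delta r(u)=r(u+b)-r(u)$. The operator $\Delta$ multiplies the $k$th Fourier coefficient by $-2$, so $8|\hat r(k)|\le\int_W|\Delta^3r|$. The region $|u|\le4R$ contributes at most $8\int_{|u|\le7R}r$ to this integral. Outside that region the segment from $u$ to $u+3b$ stays at distance more than $R$ from the origin, so the contribution is at most $|b|^3\int_{|u|>R}|\nabla^3r|$. By \eqref{eq:rbounds},
\[
|\hat r(k)|\le C\beta+C\beta^2\min(1,|k|)^{\sigma-\alpha}.
\]
Thus $\hat m(k)\ge\beta|k|^{-\alpha}(1-C\beta|k|^\sigma)-C\beta$ for $|k|\le1$, and $\hat m(k)\ge\beta|k|^{-\alpha}-C\beta$ for $|k|>1$. The first claim follows when $C\beta_0\le1/2$. \hfill$\square$

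\section*{APPENDIX C. PROOF OF L3}

The idea is to insert one more point, at a distance from $u$ that is adapted to the configuration. We construct non-negative measurable functions $\kappa_u(v,\bx)$, for $n(\bx)\le2N$, with the following properties:
\begin{enumerate}
\item[K1] $\kappa_u(v,\bx)\le C$;
\item[K2] $\sum_{v\in\bx}\kappa_u(v,\bx\setminus v)\le C$;
\item[K3] if $n(\bx)\le2N-2$, then $\lambda(u,\bx)\le C\int_W\kappa_u(v,\bx)\lambda(v,\bx\cup u)\dd v$ for almost all $u$.
\end{enumerate}
These imply L3. Indeed, K3 and the inequality $\phi(u)^2\le2\phi(u,X\cup v)^2+2[D_v\phi(u)]^2$ bound the left hand side of L3 by
\[
C\,\EE\int_{W^2}\kappa_u(v,X)\big\{\phi(u,X\cup v)^2+[D_v\phi(u)]^2\big\}\lambda_2(u,v)\dd u\dd v .
\]
The second part is at most $CB(\phi)$, by K1. In the first part we write $\lambda_2=\lambda(v,X)\lambda(u,X\cup v)$ and apply \eqref{eq:gnz} in the variable $v$. It becomes
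\[
C\,\EE\int_W\phi(u)^2\lambda(u)\sum_{v\in X}\kappa_u(v,X\setminus v)\dd u ,
\]
which is at most $C\,\EE\int\phi^2\lambda\dd u$, by K2.

For the construction, let $p_t$ be the function on $W$ with $\hat p_t(k)=e^{-t|k|^\alpha}$. Since $\alpha\le2$, it is the periodization of an isotropic stable density, and hence an even probability density. As $\alpha<d$, \eqref{eq:sums} shows that
\begin{equation}\label{eq:pbounds}
p_t\le C\quad\text{and}\quad|g*p_t|\le C\qquad\text{for }t\ge1 .
\end{equation}
Comparing Fourier coefficients gives $\partial_t(g*p_t)=N^{-1}-p_t$. In particular $g*p_1\le g+N^{-1}$ almost everywhere. Fix $u$ and put $U_\bx(t)=(V_\bx*p_t)(u)$. For $n\le2N$ we then have
\begin{equation}\label{eq:U}
U_\bx'(t)=\frac nN-\sum_{v\in\bx}p_t(u-v)\le2,\qquad U_\bx(1)\le V_\bx(u)+2 ,
\end{equation}
the latter for almost all $u$. Define
\[
w_\bx(t)=\exp\big\{-3\beta(t-1)+\beta[U_\bx(t)-U_\bx(1)]\big\},\qquad
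\kappa_u(v,\bx)=\beta\int_1^\infty w_\bx(t)\,p_t(u-v)\dd t .
\]

\noindent K1 [\eqref{eq:pbounds}, \eqref{eq:U}]: We have $w_\bx(t)\le e^{-\beta(t-1)}$ and $p_t\le C$.

\medskip\noindent K2 [\eqref{eq:pbounds}, \eqref{eq:U}]: Removing $v$ from $\bx$ changes $U_\bx(t)$ by $(g*p_t)(u-v)$, which is bounded for $t\ge1$. Hence $w_{\bx\setminus v}\le Cw_\bx$. Furthermore,
\[
\beta w_\bx(t)\sum_{v\in\bx}p_t(u-v)=-w_\bx'(t)-\beta\Big(3-\frac nN\Big)w_\bx(t)\le-w_\bx'(t).
\]
Integrating over $t\ge1$ gives $\sum_{v\in\bx}\kappa_u(v,\bx\setminus v)\le Cw_\bx(1)=C$.

\medskip\noindent K3 [\eqref{eq:pbounds}, \eqref{eq:U}]: For $n\le2N-2$ we have $z_{n+1}\ge z_n/2$. By Jensen's inequality, for $t\ge1$,
\[
\int_Wp_t(u-v)\lambda(v,\bx\cup u)\dd v\ge z_{n+1}\exp\{-\beta U_\bx(t)-\beta(g*p_t)(0)\}\ge C^{-1}z_ne^{-\beta U_\bx(t)} .
\]
Multiply by $\beta w_\bx(t)$ and integrate over $t\ge1$. The factors containing $U_\bx(t)$ cancel, and the right hand side becomes $(3C)^{-1}z_ne^{-\beta U_\bx(1)}$. This is at least $(3C)^{-1}e^{-2}\lambda(u,\bx)$. \hfill$\square$

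\section*{APPENDIX D. PROOF OF L4}

Apply \eqref{eq:ibp} with $\psi=\psi_k$ and $\Psi$ the complex conjugate of $\tilde e_k$. The vector $(\psi_k\cdot\nabla)\bar\psi_k$ is constant and $\sum_i\nabla_iH=0$, so the terms with first derivatives of $H$ cancel. What remains is
\[
\EE_n|\tilde e_k|^2=n+\beta\,\EE_n\sum_{i\ne j}K(x_i-x_j),\qquad K(u)=|k|^{-4}[1-\cos(k\cdot u)]\,(k\cdot\nabla)^2g(u).
\]
By \eqref{eq:heat}, $K=\int_0^\infty K_t\,\nu(\mathrm dt)$ away from $0$, where $K_t$ is defined like $K$ with $h_t$ in place of $g$. We treat small and large $t$ separately.

\medskip\noindent\emph{The range $t\le1$.} The kernel $h_t$ is a sum of Gaussian densities evaluated at the lifts $y\in\R^d$ of $u$, and $1-\cos(k\cdot u)\le|k|^2|y|^2/2$ for each lift. Termwise estimation gives $|K_t|\le Ch_{2t}$. Hence
\[
\int_0^1|K_t|\,\nu(\mathrm dt)\le Cg_0,\qquad\text{where }g_0=\int_0^2h_t\,\nu(\mathrm dt).
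\]
By \eqref{eq:heat}, $g=g_0-\nu([0,2])/N+g_1$, where $g_1$ is positive definite. Moreover $g_1(0)\le C$, because $h_t(0)-N^{-1}\le Ct^{-d/2}$ and $s>0$. For $n\le2N$ it follows that $H\ge\sum_{i<j}g_0(x_i-x_j)-CN$. On the other hand $\EE_nH\le0$, since $H$ has mean zero for independent uniform points and the weight $e^{-\beta H}$ is a decreasing function of $H$. So $\EE_n\sum_{i<j}g_0(x_i-x_j)\le CN$, and this range contributes at most $CN$ in absolute value to $\EE_n\sum_{i\ne j}K(x_i-x_j)$.

\medskip\noindent\emph{The range $t>1$.} Since $K_t(0)=0$,
\[
\sum_{i\ne j}K_t(x_i-x_j)=\frac1N\sum_\ell\hat K_t(\ell)|\rho_\ell|^2,\qquad
\hat K_t(\ell)=\frac{\Phi_t(\ell+k)+\Phi_t(\ell-k)-2\Phi_t(\ell)}{2|k|^4},
\]
where $\Phi_t(\xi)=(k\cdot\xi)^2e^{-t|\xi|^2}$. We have $\rho_0=n$ and $\hat K_t(0)=e^{-t|k|^2}$. The term $\ell=0$ therefore contributes
\[
\frac{n^2}N\int_1^\infty e^{-t|k|^2}\nu(\mathrm dt),
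\]
which differs from $n^2|k|^{-\alpha}/N$ by at most $CN$. The other terms contribute at most $\sum_{\ell\ne0}\omega(\ell)\EE_n|\rho_\ell|^2$ in absolute value, where
\[
\omega(\ell)=N^{-1}\int_1^\infty|\hat K_t(\ell)|\,\nu(\mathrm dt).
\]

It remains to bound $\sum_\ell\omega(\ell)$. As $|(k\cdot\nabla)^2\Phi_t(\xi)|\le C|k|^4e^{-t|\xi|^2/2}$, the second difference satisfies
\[
|\hat K_t(\ell)|\le C\int_{-1}^1e^{-t|\ell+ak|^2/2}\dd a .
\]
For $t\le L^2$ this gives $N^{-1}\sum_\ell|\hat K_t(\ell)|\le Ct^{-d/2}$. For $t>L^2$ we use $|k|\ge2\pi/L$ and obtain
\[
\sum_\ell|\hat K_t(\ell)|\le2|k|^{-2}\sum_\ell|\ell|^2e^{-t|\ell|^2}\le Ce^{-t/L^2}.
\]
Consequently $\sum_\ell\omega(\ell)\le C\int_1^\infty t^{-1-s/2}\dd t+CL^{-s}\le C$. Multiplying the contributions of the two ranges by $\beta$, and recalling that $\beta|k|^{-\alpha}=1/c_k$, we obtain L4. \hfill$\square$

\end{document}
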